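# The maximal growth rate of Euler vortex patches in a bounded domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider finitely many $C^{1,\gamma}$ vortex patches in a bounded domain, possibly touching its boundary, with $\|\omega\|_\infty=1$. We prove that their $C^{1,\gamma}$ norms are at most $\exp(Ce^{(1+2/\gamma)t/\pi})$. The best previous bound was triple exponential. In the disk, and in every smooth simply connected domain with an axis of symmetry, we construct patches that attain our bound up to the value of $C$. We also propagate all higher Hölder regularity, and we show that the optimal double exponential rate for the curvature is $3/\pi$.

## 1. Introduction

Let $D\subset\mathbb R^2=\mathbb C$ be a bounded domain. We study the Euler equation
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=u[\omega]=\nabla^\perp(-\Delta_D)^{-1}\omega,$$
where $\Delta_D$ is the Dirichlet Laplacian and $\nabla^\perp=(-\partial_2,\partial_1)$. The opposite sign convention amounts to replacing $\omega$ by $-\omega$. For bounded data there is a unique global solution $\omega(t)=\omega_0\circ\Phi_t^{-1}$, whose flow $\Phi_t$ is an area-preserving homeomorphism of $\overline D$ [Y, MP].

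A *$C^{m,\gamma}$ patch datum*, with $0<\gamma<1$, is a function
$$\omega_0=\sum_{k=1}^N\theta_k\chi_{\Omega_k},$$
where the $\Omega_k\subset D$ are $C^{m,\gamma}$ Jordan domains with disjoint closures. They may touch $\partial D$. Put $\Omega_k(t)=\Phi_t(\Omega_k)$. As in [L], $\|\Omega\|_{C^{m,\gamma}}$ is the norm of a constant-speed parametrization of $\partial\Omega$. **We normalize $\|\omega_0\|_\infty=1$.** For general data, replace $t$ by $\|\omega_0\|_\infty t$.

### Known results

In the plane, global regularity of patches is due to Chemin [C], with another proof by Bertozzi and Constantin [BC]. For patches touching a wall, Depauw [De] proved local regularity, and Dutrifoy [Du] proved global regularity with a loss in the Hölder exponent. Kiselev, Ryzhik, Yao and Zlatoš [KRYZ] removed this loss in the half-plane.

Li [L] treated the disk, and Kiselev and Li [KL] treated bounded $C^4$ domains. They bounded the $C^{1,\gamma}$ norm by a double exponential for one patch, and for an odd pair in the disk. For general data they obtained a **triple exponential** bound and left its sharpness open. Adapting the construction of Kiselev and Šverák [KS], they also gave an odd pair with double exponential growth, without matching rates. To my knowledge these are the best previous results for patches in bounded domains.

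For smooth vorticity, Zlatoš [Z] proved that $\limsup t^{-1}\log\log\|\nabla\omega(t)\|_\infty\le 2/\pi$, and that this rate is attained in the half-plane and in symmetric domains.

### New results

**Theorem 1.** Let $D$ be a bounded $C^{2,\gamma}$ domain and $\omega_0$ a $C^{1,\gamma}$ patch datum. Then the $\Omega_k(t)$ remain $C^{1,\gamma}$ Jordan domains with disjoint closures. With $C=C(D,\gamma,\omega_0)$, for all $t\ge0$,
$$\max_k\|\Omega_k(t)\|_{C^{1,\gamma}}\le\exp\big(Ce^{(1+2/\gamma)t/\pi}\big),\qquad \|\nabla u(t)\|_\infty\le Ce^{(1+2/\gamma)t/\pi}.$$

**Theorem 2.** Let $D$ be smooth and bounded, let $m\ge2$, and let $\omega_0$ be a $C^{m,\gamma}$ patch datum. Then the patches remain $C^{m,\gamma}$. For each $\lambda>3/\pi$ there is $C$ such that
$$\max_k\|\Omega_k(t)\|_{C^{m,\gamma}}\le\exp(Ce^{\lambda t})\qquad(t\ge0).$$

**Theorem 3.** Let $D$ be smooth, bounded, simply connected and symmetric about a line. Let $1<s<3$ and $\kappa=\frac{s+1}{s-1}$. There is a patch datum $\chi_\Omega-\chi_{\Omega^*}$, where $\Omega^*$ is the mirror image of $\Omega$, with the following properties.

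1. The curve $\partial\Omega$ is smooth except at one point, near which it is a smooth diffeomorphic image of the graph of $x_+^s$.
2. For some $c>0$ and all large $t$, the tangent to $\partial\Omega(t)$ turns by at least $1/4$ along an arc of length at most $\exp(-ce^{\kappa t/\pi})$. Moreover, $\|\nabla u(t)\|_\infty\ge ce^{\kappa t/\pi}$.

Taking first $s=1+\gamma$, and then $s=2+\gamma$ with $\gamma\downarrow0$, gives the following.

**Corollary.** Let $D$ be as in Theorem 3, for example a disk.

(a) Both bounds in Theorem 1 are attained for all large $t$, up to the value of $C$. In particular,
$$\max_{\omega_0}\ \limsup_{t\to\infty}\frac{\log\log\big(e+\max_k\|\Omega_k(t)\|_{C^{1,\gamma}}\big)}{t}=\frac1\pi\Big(1+\frac2\gamma\Big),$$
where $\omega_0$ ranges over normalized $C^{1,\gamma}$ patch data.

(b) The supremum of the corresponding rate for the maximal curvature, over normalized data that are $C^{2,\gamma}$ for some $\gamma>0$, is $3/\pi$.

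These rates exceed the rate $2/\pi$ for smooth vorticity, and the mechanism is different. Informally, suppose a patch boundary leaves the wall like $y=|x|^s$. The strain $(x,y)\mapsto(e^{-I}x,e^Iy)$ makes it look like a right angle down to the scale $e^{-\kappa I}$. This corner induces a strain rate $I'\approx\kappa I/\pi$, so it sharpens itself. The second patch serves only to keep the large scales from reversing the strain. I do not prove sharpness for a single patch, or for domains without symmetry.

### Classical tools

Besides Yudovich's theory and global well-posedness for Hölder vorticity [MP], we use three facts.

- *Schauder estimates* [GT]. In a $C^{k,\gamma}$ domain, $k\ge2$, harmonic extension is bounded from $C^{k,\gamma}(\partial D)$ to $C^{k,\gamma}(\overline D)$. The usual local version also holds.
- *Kellogg–Warschawski* [P]. The Riemann map of a $C^{k,\gamma}$ Jordan domain is a $C^{k,\gamma}$ diffeomorphism of the closures.
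- *Plemelj–Privalov* [M]. The Cauchy integral over a $C^1$ Jordan curve maps $C^\gamma$ densities boundedly to functions that are $C^\gamma$ on each side. For curves of diameter comparable to $1$, the bound depends only on $\gamma$ and the chord-arc constant.

Hölder seminorms $[\,\cdot\,]_\gamma$ always use Euclidean distance. We write
$$\|g\|_{r,E}=\sup_E|g|+r^\gamma[g]_{\gamma,E}.$$
This norm is submultiplicative. On a positively oriented curve, $\tau$ is the unit tangent and $\partial_\tau$ is the arclength derivative.

## 2. Two potential estimates

Let $G$ be the Green function of $D$. Put $K(x,z)=2\partial_x^2G(x,z)$, where $\partial=\frac12(\partial_1-i\partial_2)$.

If $D$ is simply connected, with Riemann map $F$ onto the unit disk, then
$$2\partial_xG(x,z)=-\frac{F'(x)}{2\pi}\Big[\frac1{a-b}+\frac{\bar b}{1-a\bar b}\Big],\qquad a=F(x),\quad b=F(z).\tag{2.1}$$

For general $D$, this formula holds locally in $x$, up to a term bounded in $C^{1,\gamma}$ uniformly in $z$. To see this, fix a component of $\partial D$. It bounds a simply connected region of the sphere containing $D$; let $F$ and $G_0$ be the Riemann map and Green function of that region. For $x$ away from the other components, $G_0-G$ is uniformly bounded, by the maximum principle in $z$. It is harmonic in $x$ and vanishes on the chosen component, so the Schauder estimates apply.

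Since $|1-a\bar b|\ge|a-b|\ge c|x-z|$, differentiation gives
$$K(x,z)=\frac{F'(x)^2}{2\pi}\Big[\frac1{(a-b)^2}-\frac{\bar b^2}{(1-a\bar b)^2}\Big]+O(|x-z|^{-1}).\tag{2.2}$$
We also obtain $|\partial_xG|\le C|x-z|^{-1}$ and
$$|K(x,z)|\le \frac C{|x-z|^{2}},\qquad |K(x,z)-K(y,z)|\le \frac{C|x-y|^\gamma}{|x-z|^{2+\gamma}}\quad\text{if }|x-z|\ge2|x-y|.\tag{2.3}$$
If $D$ is smooth, then also $|\partial_x^jK|\le C_j|x-z|^{-2-j}$.

For $|f|\le1$, $x\in\overline D$ and $h>0$, define
$$S_h(x)=\int_{D\setminus B(x,h)}K(x,z)f(z)\,dz,\qquad T_h(x)v=i\,\overline{S_h(x)v}.$$
The real linear map $T_h(x)$ has norm $|S_h(x)|$. It is the gradient at $x$ of the velocity induced by the vorticity outside $B(x,h)$.

**Lemma 1.** If $x,y\in\overline D$ and $|x-y|\le h$, then
$$u[f](y)-u[f](x)=T_h(x)(y-x)+O(h),\tag{2.4}$$
$$|S_h(x)-S_h(y)|\le C,\qquad |S_h(x)-S_{h'}(x)|\le C|\log(h/h')|.\tag{2.5}$$
If $0\le f\le1$, then
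$$|S_h(x)|\le\frac1\pi\log_+\frac1h+C.\tag{2.6}$$
Consequently, (2.6) holds for $|f|\le 1$ with $2/\pi$ in place of $1/\pi$ (compare [Z]).

*Proof.* The bounds (2.5) follow from (2.3). For (2.4), use $\overline{u[f]}=-2i\int\partial_xG\,f\,dz$, and join $x$ to $y$ by a path in $\overline D$ of length $O(h)$. For a large constant $C$, the region $|z-x|<Ch$ contributes $O(h)$. On its complement, the first-order Taylor remainder of $\partial_xG$ is $O(h^{1+\gamma}|x-z|^{-2-\gamma})$. Its integral is also $O(h)$.

For (2.6), use (2.2) and change variables to $b=F(z)$. Since $|F'(x)/F'(z)|^2=1+O(|x-z|)$, it suffices to bound
$$\frac1{2\pi}\int_{|b|<1,\ |b-a|>ch}\Big(\operatorname{Re}\zeta\Big[\frac1{(a-b)^2}-\frac{\bar b^2}{(1-a\bar b)^2}\Big]\Big)_+db$$
uniformly over $|\zeta|=1$. Rotate so that $a=1-d\in[0,1]$.

On $|b-a|<2d$, the second term in the bracket has modulus at most $d^{-2}$, so it contributes $O(1)$. Since $\int_0^{2\pi}(\cos2\varphi)_+d\varphi=2$, the first term contributes at most $\frac1\pi\log_+\frac{2d}{ch}$.

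On $|b-a|>\max(2d,ch)$, write $1-b=re^{i\varphi}$ with $|\varphi|<\pi/2$. The bracket equals
$$-2ir^{-2}\sin2\varphi+O(dr^{-3}+r^{-1}).$$
The error has bounded integral, and $\int_{-\pi/2}^{\pi/2}(\pm\sin2\varphi)_+d\varphi=1$. So this region contributes at most $\frac1\pi\log_+\frac1{\max(2d,ch)}+C$. Adding the two contributions proves (2.6). ∎

Fix a smooth Jordan domain $V_0$ with
$$(-3,3)\times(0,6)\subset V_0\subset(-4,4)\times(0,7).$$
Call $V$ an *$r$-piece* if, after a rigid motion and dilation by $1/r$, it is either $B(0,2)$ or the image of $V_0$ under a shear $(x_1,x_2)\mapsto(x_1,x_2+f(x_1))$. Here $\|f\|_{C^{1,\gamma}[-4,4]}$ is required to be at most a fixed constant, say $100$.

**Lemma 2.** Let $V$ be an $r$-piece with $\overline V\subset D$ and $r\le c(D)$. On each of the sets $E=V$ and $E=\overline D\setminus\overline V$,
$$\|\nabla u[\chi_V]\|_{r,E}\le C.$$
Suppose also that $D$ is smooth, that $M\ge1/r$, and that $\|\partial_\tau^j\tau\|_{r,\partial V}\le CM^j$ for $j\le n$. Then
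$$\|\nabla^{j+1}u[\chi_V]\|_{r,E}\le C'M^j\qquad(j\le n).$$
The constants do not depend on $\operatorname{dist}(V,\partial D)$.

*Proof.* We treat both claims together; the first is the case $j=0$. Let $P=-\frac1{2\pi}\log|\cdot|*\chi_V$. Off $\partial V$, the function $\Delta P$ is locally constant. The Cauchy–Pompeiu formula and integration by parts give
$$\partial^{j+2}P(x)=\frac1{8\pi i}\oint_{\partial V}\frac{(\bar\tau\partial_\tau)^j(\bar\tau^2)}{\zeta-x}\,d\zeta .$$
By Plemelj–Privalov and scaling, $\nabla^{j+2}P$ has $\|\cdot\|_r$ norm at most $CM^j$ on each side of $\partial V$.

All of $\partial D$ lies on the outer side. Therefore $\|P\|_{C^{j+2,\gamma}(\partial D)}\le Cr^{-\gamma}M^j$. The harmonic extension $P_0$ of $P|_{\partial D}$ satisfies the same bound on $\overline D$. Since $u[\chi_V]=\nabla^\perp(P-P_0)$, the Hölder bounds follow.

At points of $\overline D$ at distance at least $r$ from $V$, the kernel bounds give $|\nabla^{j+2}(P-P_0)|\le Cr^{-j}$. Hence $|\nabla^{j+2}P_0|\le CM^j$ at those points. Every point of $\overline D$ is within $Cr$ of such a point, so the Hölder bound on $\nabla^{j+2}P_0$ extends this estimate to $\overline D$. ∎

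## 3. Proof of Theorem 1

We follow a transported tangent field, as in [C, BC], and use a local length scale, as in [KRYZ]. To avoid the third exponential, we measure the Hölder norm of this field across all patches at once. To get the sharp rate, we isolate every logarithm in the matrices $T_h$.

### Regularization

Let $z_k:\mathbb T\to\partial\Omega_k$ be a positively oriented constant-speed parametrization. Let $n_k:\mathbb T\to\mathbb R^2$ be smooth and point strictly into $\Omega_k$. For small $\eta_0$, the map
$$Z_k(\alpha,\eta)=z_k(\alpha)+\eta n_k(\alpha),\qquad 0\le\eta\le\eta_0,$$
is a bi-Lipschitz embedding. For $\eta>0$, the curves $Z_k(\cdot,\eta)$ bound nested domains $\Omega_k^\eta\Subset\Omega_k$.

Let $\nu$ be a smooth probability density supported in $[\varepsilon,2\varepsilon]$, and set
$$\omega_0^\varepsilon=\sum_k\theta_k\int\chi_{\Omega_k^\eta}\,\nu(\eta)\,d\eta.$$
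This function is $C^{1,\gamma}$. It generates a global classical solution, whose velocity and flow are $C^{1,\gamma}$ locally uniformly in time. We estimate this solution with constants independent of $\varepsilon$, and drop the superscript.

Call the curves $\partial\Omega_k^\eta(t)$, $\eta\in[\varepsilon,2\varepsilon]$, *leaves*. Let $\Gamma(t)$ be their union over all $k$ and $\eta$. On $\Gamma(t)$ define $w=\partial_\alpha(\Phi_t\circ Z_k)$. Its material derivative is $D_tw=\nabla u\,w$. Put
$$A=\max\{\sup_\Gamma|w|,\ [w]_{\gamma,\Gamma}\},\qquad r_x=c_0\Big(\frac{|w(x)|}{A}\Big)^{1/\gamma},\qquad \rho=\min_{x\in\Gamma}r_x .$$
Since the patches are initially separated, $A(0)\le C$. Also $\min|w(0)|\ge c$.

Fix $c_0$ small enough that Lemma 2 applies for $r\le c_0$, and that $\tau=w/|w|$ satisfies
$$|\tau-\tau(x)|\le\tfrac1{100},\qquad[\tau]_\gamma\le r_x^{-\gamma},\qquad |w|\le2|w(x)|\qquad\text{on }\Gamma\cap B(x,20r_x).$$

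### Local decomposition

Fix a time, a point $x\in\Gamma$, and $r\le r_x$. Use coordinates in which $x=0$, $\tau(x)=1$ and $r=1$.

In the square $[-10,10]^2$, each leaf crosses vertical lines transversally, and each upward crossing enters the interior of that leaf. Hence a leaf meets each vertical segment of the square at most once. If a leaf meets $B(0,2)$, its part in the square is therefore a single graph over $[-10,10]$. The graph function satisfies $|f|<3$, $|f'|\le1/50$ and $[f']_\gamma\le2$, and the interior lies above the graph.

For such a leaf, let $V_k^\eta$ be the shear of $V_0$ by $f$. For any other leaf, let $V_k^\eta=\Omega_k^\eta(t)\cap B(0,2)$, which is empty or the whole disk.

In the original coordinates, each nonempty $V_k^\eta$ is an $r$-piece. It is contained in $\Omega_k^\eta(t)\cap B(x,20r)$, and it agrees with $\Omega_k^\eta(t)$ in $B(x,2r)$. Thus
$$u=\sum_k\theta_k\int u[\chi_{V_k^\eta}]\,\nu(\eta)\,d\eta+u_{\rm far}.\tag{3.1}$$
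The vorticity of $u_{\rm far}$ is bounded by $1$, vanishes in $B(x,2r)$, and equals $\omega$ outside $B(x,20r)$. From now on $T_h$ is formed with $f=\omega$. By (2.3),
$$\|\nabla u_{\rm far}-T_r(x)\|_{r,\,B(x,r)\cap\overline D}\le C.\tag{3.2}$$
Together with Lemma 2, this gives
$$|\nabla u-T_r(x)|\le C\quad\text{on }B(x,r)\cap\overline D.\tag{3.3}$$

For $r=r_x$, we claim also that
$$\big[(\nabla u-T_{r}(x))\,w\big]_{\gamma,\,\Gamma\cap B(x,r)}\le CA.\tag{3.4}$$
Indeed, if $\|g\|_r\le C$ on a subset of $\Gamma\cap B(x,r)$, then on that subset
$$[gw]_\gamma\le C\big(A+r^{-\gamma}|w(x)|\big)\le CA.$$
This handles the far field by (3.2). By Lemma 2, it also handles $\nabla u[\chi_V]\,w$ on each side of each piece $V$.

The set $\partial V\cap B(x,r)$ is part of a leaf, so $w$ is defined there and is tangent to it. Since $u[\chi_V]$ is continuous, the two one-sided values of $\nabla u[\chi_V]\,w$ agree there. Given two points on opposite sides, compare each with a point of $\partial V$ on the segment joining them. This gives the bound across $\partial V$. Integrating in $\eta$ proves (3.4).

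### Estimates with the sharp constant

By (2.4) and (2.6), the distance $\ell$ between any two particles satisfies
$$|\ell'|\le\Big(\frac2\pi\log_+\frac1\ell+C\Big)\ell.$$
Different patches therefore stay at distance at least $\exp(-Ce^{2t/\pi})$.

For $x\in\Gamma$, apply (2.6) to the patch containing $x$, whose vorticity has one sign. Apply (2.3) to the other patches. This gives
$$|T_h(x)|\le\frac1\pi\log_+\frac1h+Ce^{2t/\pi}.\tag{3.5}$$

**Lemma 3.** Let $\Lambda=\frac1\pi\log\frac1\rho+C_*e^{2t/\pi}$, with $C_*$ large. For all $x,y\in\Gamma$,
$$|\nabla u(x)|\le\Lambda,\qquad|u(x)-u(y)|\le\Lambda|x-y|,\qquad[\nabla u\,w]_{\gamma,\Gamma}\le\Lambda A.$$
Moreover, $\|\nabla u\|_{L^\infty(D)}\le C\Lambda$.

*Proof.* The first bound follows from (3.3) and (3.5).

Put $h=|x-y|$. If $h\le cr_x$, the second bound follows by integrating (3.3) along a path of length $O(h)$. Otherwise it follows from (2.4) and (3.5).

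For the third bound, assume $r_y\le r_x$. If $h<r_x$, use (3.4) and (3.5). If $h\ge r_x$, then for $z\in\{x,y\}$, estimates (3.3) and (2.5) give
$$|(\nabla u(z)-T_h(x))w(z)|\le C\Big(1+\log\frac h{r_z}\Big)Ar_z^\gamma\le CAh^\gamma .$$
Hence
$$|(\nabla u\,w)(x)-(\nabla u\,w)(y)|\le(|T_h(x)|+C)Ah^\gamma,$$
and (3.5) applies.

Within distance $\rho$ of $\Gamma$, the last assertion follows from (3.3). At any other point $y$, the vorticity is constant on $D\cap B(y,\rho)$. Subtract this constant and use (2.3) and $u[1]\in C^1(\overline D)$. This gives $|\nabla u(y)|\le C\log(1/\rho)$. ∎

### Conclusion

Let $I(t)=\int_0^t\Lambda$. Along a pair of trajectories in $\Gamma$, the quotient $Q=|w(x)-w(y)|/|x-y|^\gamma$ satisfies $Q'\le\Lambda A+\gamma\Lambda Q$. Also $|D_tw|\le\Lambda|w|$. Gronwall's inequality gives
$$A\le Ce^{(1+\gamma)I},\qquad ce^{-I}\le|w|\le Ce^{I}.$$
Therefore $\log(1/\rho)\le(1+2/\gamma)I+C$, and
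$$I'\le\frac{1+2/\gamma}{\pi}\,I+Ce^{2t/\pi}.$$
Since $1+2/\gamma>2$, we conclude that
$$I+\Lambda\le Ce^{(1+2/\gamma)t/\pi}.\tag{3.6}$$

The curves $\Phi^\varepsilon_t\circ Z_k(\cdot,\varepsilon)$ thus have $C^{1,\gamma}$ norm at most $Ce^{CI}$ and speed at least $ce^{-I}$.

The flows $\Phi^\varepsilon$ and their inverses are equicontinuous on bounded time intervals, by the log-Lipschitz bound. Any limit is the flow of a Yudovich solution with datum $\omega_0$. By uniqueness, $\Phi^\varepsilon\to\Phi$ locally uniformly. By Arzelà–Ascoli, the bounds pass to $\Phi_t\circ z_k$ and to $\nabla u$. The limiting patches are Jordan domains with disjoint closures because $\Phi_t$ is a homeomorphism. Reparametrizing at constant speed costs a factor $Ce^{CI}$. Theorem 1 now follows from (3.6). ∎

## 4. Proof of Theorem 2

Choose $\beta\in[\gamma,1)$ with $(1+2/\beta)/\pi\le\lambda$. Apply Section 3 with exponent $\beta$, and keep its $\rho$, $\Lambda$ and $I$. Then $I\le Ce^{\lambda t}$ and $\rho^{-1}\le Ce^{CI}$.

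All norms below have exponent $\gamma$. On each leaf, $\|\tau\|_\rho\le C$. The regularized vorticity is now $C^{m,\gamma}$, so the leaves remain $C^{m,\gamma}$.

Put $n=m-1$ and
$$B=\sup_{\rm leaves}[\partial_\tau^n\tau]_\gamma,\qquad M=\rho^{-1}+(\rho^\gamma B)^{1/n}.$$
Leaves are graphs at scale $\rho$. Interpolation on arcs of length comparable to $\rho$ gives
$$\|\partial_\tau^j\tau\|_\rho\le CM^j\qquad(0\le j\le n).\tag{4.1}$$
By the chain rule, the same bounds hold on the boundaries of the pieces in (3.1), taken with $r=\rho$. Lemma 2 therefore applies to these pieces.

Inside $B(x,\rho)$, a fixed leaf lies on one side of each piece that comes from another leaf. Its own piece corresponds to a single value of $\eta$, which has measure zero. In this ball the far field satisfies $|\nabla u_{\rm far}|\le C\Lambda$, and $|\nabla^{j+1}u_{\rm far}|\le C\rho^{-j}$ for $j\ge1$. Differentiating (3.1) along the leaf and using (4.1), we obtain
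$$\|\partial_\tau^{j+1}u\|_\rho\le C\Lambda M^j\qquad(0\le j\le n).\tag{4.2}$$
This holds on the entire leaf, since pairs at distance at least $\rho$ are controlled by the supremum norm.

Along a moving leaf,
$$D_t\tau=\partial_\tau u-(\tau\cdot\partial_\tau u)\tau,\qquad D_t\partial_\tau=\partial_\tau D_t-(\tau\cdot\partial_\tau u)\partial_\tau .$$
Hence $D_t\partial_\tau^n\tau$ is a finite sum of products. Each product contains exactly one factor $\partial_\tau^{j+1}u$, and derivatives of $\tau$ of total order $n-j$. By (4.1) and (4.2),
$$[D_t\partial_\tau^n\tau]_\gamma\le C\Lambda\rho^{-\gamma}M^n\le C\Lambda(B+\rho^{-n-\gamma}).$$
Following Hölder quotients along trajectories, as before, gives
$$B(t)\le C+C\int_0^t\Lambda\,(B+e^{CI}).$$
Thus $B\le Ce^{CI}$. The leaves have length at most $Ce^I$, so their constant-speed parametrizations have $C^{m,\gamma}$ norm at most $Ce^{CI}$. Letting $\varepsilon\to0$ proves the theorem. ∎

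## 5. Proof of Theorem 3

Put $q=s-1$. Then
$$\kappa>2,\qquad q\kappa=s+1,\qquad q(\kappa-1)=2.$$
We choose four large parameters in the order $C_1,R,\sigma_0,L_0$. In Steps 1–3, the constants $C$ and $O(1)$ do not depend on $R$, $\sigma_0$ or $L_0$.

### Coordinates and strain

Let $\Psi$ map $D$ conformally onto the upper half-plane $\{\xi=(x,y):y>0\}$, so that the symmetry becomes $x\mapsto-x$. We work in $|\xi|\le3$, where $\Psi^{-1}$ is smooth and bi-Lipschitz. We keep the names $\omega$ and $\Omega$ in these coordinates. Particles move with velocity $v=\Psi'u$.

For real $|x|\le1$ and $0<r\le1$, define
$$\sigma(x,r)=\frac1\pi\int_r^1\int_0^\pi\omega(x+he^{i\varphi})\sin2\varphi\,d\varphi\,\frac{dh}h .$$
Set $\sigma=0$ for $r>1$.

In these coordinates, the principal part of (2.2) at the boundary point $x$ is
$$\frac{(\Psi')^2}{2\pi}\big[(x-\xi)^{-2}-(x-\bar\xi)^{-2}\big].$$
Hence $S_r=-i(\Psi'/\overline{\Psi'})\,\sigma(x,r)+O(1)$ at that point. Lemma 1 yields the following version of the key lemma of [KS]:
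$$v(x+X,Y)-v(x,0)=\sigma(x,r)(-X,Y)+O(r),\qquad r=|(X,Y)|\le1,\tag{5.1}$$
$$|\sigma(x,r)-\sigma(x',r)|\le C\ \text{ if }|x-x'|\le r,\qquad|\sigma(x,r)-\sigma(x,r')|\le\tfrac2\pi\big|\log\tfrac r{r'}\big|.\tag{5.2}$$
The last bound is immediate from the definition. Its constant improves to $1/\pi$ if $0\le\omega\le1$ on the half-annulus concerned.

### The initial datum

Choose $r_0$ with $\frac2\pi\log(1/r_0)=\sigma_0+1$. Put $p_0=r_0/(10R)$ and $a_0=p_0e^{-L_0}$. Let $D^+$ be the half of $D$ where $x>0$.

Choose a Jordan domain $\Omega\subset D^+$, with closure disjoint from the axis, such that:

- in the half-disk of radius $4Rp_0$ about $(p_0,0)$, it is the set $\{y>a_0((p_0-x)_+/a_0)^s\}$;
- its boundary is smooth except at $(p_0,0)$;
- $|D^+\setminus\Omega|$ is so small that the image of any set of this area meets $\{|\xi|<1\}$ in measure at most $r_0^2$.

These requirements are compatible. For large $L_0$, the prescribed graph leaves the half-disk within $\{x>3p_0/4\}$. The area it omits from the quadrant is at most $4Rp_0^2=r_0^2/(25R)$. Outside the half-disk, let $\partial\Omega$ follow $\partial D^+$ closely.

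The solution with datum $\chi_\Omega-\chi_{\Omega^*}$ stays odd in $x$, and equals $\chi_{\Omega(t)}$ for $x>0$. As in [KS], conservation of area gives
$$\sigma(0,r)\ge\sigma(0,r_0)\ge\sigma_0\qquad(r\le r_0,\ t\ge0).\tag{5.3}$$

Let $(p(t),0)$ be the trajectory of $(p_0,0)$. From now on write
$$X=x-p,\qquad Y=y,\qquad r=|(X,Y)|,\qquad\sigma(r)=\sigma(p,r).$$
By symmetry $v(0,0)=0$. So (5.1)–(5.3) give
$$p'/p=-\sigma(p)+O(1)<0.\tag{5.4}$$
Applying (5.1) at the wall points $p$ and $p+X$, we see that particles near $p$ satisfy
$$X'=-\sigma(r)X+O(r),\qquad Y'=\sigma(r)Y+O(r),\qquad Y'/Y=\sigma(p+X,Y)+O(1).\tag{5.5}$$

Define the corner scale $a(t)$ by
$$a'/a=-\kappa\sigma_*-C_1,\qquad\sigma_*:=\sigma(a),\qquad a(0)=a_0.$$
The right side is continuous in $t$ and Lipschitz in $\log a$, so $a$ exists for all time. Put
$$L=\log\frac pa,\qquad a_+=2a\,e^{(2+4/q)\sqrt L},\qquad H=a\Big(\frac{|X|}a\Big)^s,\qquad\delta(r)=\frac14\Big(1+\log_+\frac pr\Big)^{-2/3}.$$
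Slowly narrowing cones are also used in [Z] to obtain a sharp constant.

### The bootstrap

The interface $\Sigma(t)=\partial\Omega(t)\cap\{Y>0\}$ is transported by the flow. Consider the following weak and strong conditions.

**(W)** $L\ge L_0/2$, and every point of $\Sigma(t)$ with $r<Rp$ satisfies
$$r<a/2\ \Rightarrow\ Y\le2a(r/a)^s,\qquad\quad r>a_+\ \Rightarrow\ |X|\le2\delta(r)Y.$$

**(S)** $L\ge L_0$, and every point of $\Sigma(t)$ with $r\le2Rp$ satisfies
$$Y<a\ \Rightarrow\ X<0\text{ and }Y\le H,\qquad\quad r>a_+/2\ \Rightarrow\ |X|\le\delta(Y)Y.$$

Initially the interface near $p$ is $\{X<0,\ Y=H\}$, so both conditions hold when $L_0$ is large. We assume (W) on $[0,T]$ and prove (S) on $[0,T]$.

### Step 1. Strain estimates

By (W), the connected regions
$$\mathcal R_+=\{a_+<r<Rp,\ X>2\delta(r)Y\},\qquad\mathcal R_-=\{a_+<r<p,\ X<-2\delta(r)Y\}$$
of the open half-plane do not meet $\Sigma(t)$. They contain the points $(X,Y)=(\pm p/2,p/4)$, which move continuously and so never cross the interface. From the initial datum we conclude that
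$$\omega=1\text{ on }\mathcal R_+,\qquad\omega=0\text{ on }\mathcal R_-.\tag{5.6}$$

On a half-circle about $p$ of radius $h\in(a_+,p)$, it follows that
$$\int_0^\pi\omega\sin2\varphi\,d\varphi\ge1-8\delta(h)^2.$$
Since $\int_0^p\delta(h)^2\,dh/h\le C$, we get
$$\sigma(r)\ge\sigma(p)+\frac1\pi\log\frac pr-C\qquad(a_+\le r\le p).\tag{5.7}$$
By (5.2), this implies
$$\sigma_*\ge\sigma(p)+L/\pi-C\sqrt L.\tag{5.8}$$

On a half-circle of radius $h<a/2$, the vorticity is constant on the arc $\sin\varphi>2(h/a)^q$. Since $\int_0^\pi\sin2\varphi\,d\varphi=0$, the angular integral is $O((h/a)^q)$. Thus
$$\sigma(r)=\sigma_*+O(1)\qquad(r\le2a).\tag{5.9}$$
Combining (5.2), (5.3) and (5.7)–(5.9), we obtain for large $L_0$
$$\sigma(r)\ge\sigma_0-C+\frac1{2\pi}\min\Big\{\log_+\frac pr,\ L\Big\}\qquad(r\le2Rp).\tag{5.10}$$

The region $\mathcal R_+$ contains the sector $\{4p<|\xi|<Rp/2,\ 0<\arg\xi<\pi/4\}$. The integrand defining $\sigma(0,\cdot)$ is nonnegative. Moving the center to $0$ by (5.2) therefore gives
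$$\sigma(p)-\sigma(2Rp)\ge\frac1\pi\log R-C.\tag{5.11}$$

Finally, we claim that
$$\sigma(p+X,H)=\sigma_*+O(1)\qquad(0<|X|\le a).\tag{5.12}$$
By (5.2) and (5.9), $\sigma(p+X,|X|)=\sigma_*+O(1)$. If $|X|\ge a/4$, then $H$ is comparable to $|X|$, and the claim follows. Otherwise, by (W), the interface within distance $|X|$ of $p+X$ has height at most $16H$. On the half-circle of radius $h\in(H,|X|)$ about $p+X$, the vorticity is then constant above that height. The angular integral is therefore $O(H/h)$. Integration against $dh/h$ proves (5.12).

### Step 2. Growth of $L$

By (5.4), (5.8) and $\sigma(p)\ge0$,
$$L'=\kappa\sigma_*+C_1-\sigma(p)+O(1)\ge\frac\kappa\pi L-C\sqrt L.$$
Hence
$$(\sqrt L)'\ge\frac\kappa{2\pi}\sqrt L-C.\tag{5.13}$$
For large $L_0$, the function $L$ is increasing, and
$$L(t)\ge\tfrac14L_0\,e^{\kappa t/\pi}.\tag{5.14}$$

### Step 3. Confinement of the interface

**(a) No particle enters $\{r\le2Rp\}$.** At $r=2Rp$, estimates (5.4), (5.5) and (5.11) give
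$$(\log(r/p))'\ge\sigma(p)-\sigma(2Rp)-C>0$$
for large $R$. So an interface particle that lies in this half-disk at some time has been there since $t=0$, when it satisfied $X<0$ and $Y=H$. Fix such a particle.

**(b) It satisfies $X\le Y/4$.** At $X=Y/4$ we have $(X/Y)'=-\sigma(r)/2+O(1)$. This is negative for large $\sigma_0$.

**(c) It never enters $\{Y<a,\ X>-a(Y/a)^{1/s}\}$.** On the top boundary $Y=a$ of this set, (b) gives $|X|\le a$. Hence
$$(\log(Y/a))'=(1+\kappa)\sigma_*+C_1+O(1)>0.$$
On the side boundary we have $Y=H\le|X|\le a$. By (5.5), (5.9) and (5.12),
$$(\log(H/Y))'=-s\sigma_*+q(\kappa\sigma_*+C_1)-\sigma_*+O(1)=qC_1+O(1).$$
The last $O(1)$ does not depend on $C_1$. Fix $C_1$ so that this derivative is positive. This proves the first implication in (S).

**(d) Once in the cone $\{|X|\le\delta(Y)Y\}$, it stays there.** On the boundary of the cone, (c) forces $Y\ge a$. So $j:=\log_+(p/Y)\le L$, and $r\le2Y$. By (5.5) and (5.10),
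$$\Big(\frac{|X|}Y\Big)'=-2\sigma(r)\delta(Y)+O(1)\le-\frac{\sigma_0-C+j/(2\pi)}{2(1+j)^{2/3}}+C.$$
For large $\sigma_0$, this is negative for every $j\ge0$. Meanwhile $Y$ increases and $p$ decreases, so $\delta(Y)$ does not decrease.

**(e) Outside the cone, it satisfies $r\le a_+/2$.** By (d), a particle outside the cone has always been outside it. In particular $X<0$. Put
$$U=\log(|X|/a),\qquad g=\log(Y/|X|),\qquad d=\min\{qU,\ qU/2\}-g.$$
We have
$$e^g\le4(1+L)^{2/3}.\tag{5.15}$$
For $Y\ge a$, this follows from the definition of the cone. For $Y<a$, part (c) gives $g\le0$.

We claim that $d\le\sqrt L$. Initially $d\le0$. It suffices to show that whenever $d=\sqrt L$, a branch attaining the minimum has derivative smaller than $(\sqrt L)'$.

*Case $U\le0$.* Here $qU-g=\log(H/Y)=\sqrt L$, so $Y<H\le|X|\le a$. Since $0\le\omega\le1$ for $r\le2a$, estimates (5.2) and (5.12) give
$$\sigma(p+X,Y)\ge\sigma_*-\sqrt L/\pi-C.$$
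The computation in (c) now yields
$$(qU-g)'\le\sqrt L/\pi+C.$$
By (5.13) and $\kappa>2$, this is smaller than $(\sqrt L)'$ for large $L_0$.

*Case $U>0$.* Here $qU/2-g=\sqrt L$. With (5.15), this gives $|g|\le\sqrt L$ and $U\le4\sqrt L/q$. Thus $r$ and $Y$ are both within a factor $e^{C\sqrt L}$ of $a$. By (5.2), both $\sigma(r)$ and $\sigma(p+X,Y)$ equal $\sigma_*+O(\sqrt L)$. Also $r/|X|\le CL^{2/3}$ by (5.15). Then (5.5) gives
$$U'=(\kappa-1)\sigma_*+O(L^{2/3}),\qquad g'=2\sigma_*+O(L^{2/3}).$$
By (5.8),
$$(qU/2-g)'=-\sigma_*+O(L^{2/3})<0<(\sqrt L)'.$$

This proves the claim. Together with (5.15), it gives $U\le4\sqrt L/q$. Hence
$$r\le ae^U(1+e^g)\le a_+/2,$$
which is the second implication in (S).

### Step 4. Continuation and conclusion

Condition (W) is closed in time, because its hypotheses on $r$ are open and its conclusions are closed.

Suppose (S) holds at time $T$. By Theorem 1, the velocity is Lipschitz locally uniformly in time. So $|X'|\le C_Tr$ and $|Y'|\le C_TY$ near time $T$. As $t\downarrow T$, uniformly over the particles concerned,
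$$Y(t)/Y(T)\to1,\qquad (X(t)-X(T))/r(T)\to0.$$
Condition (S) has a factor $2$ to spare in every range and inequality of (W). Also $\delta(Y)\le\delta(r)$, and $\delta(r)$ is bounded below for $r>a_+/2$. Hence (W) holds slightly beyond $T$.

Thus (W), and with it (5.6), (5.8) and (5.14), holds for all time.

The $C^1$ curve $\partial\Omega(t)$ passes through $(p,0)$ and is tangent to the wall there. Follow it from that point, starting in the direction $(-1,0)$, for length $2a_+$. Suppose its tangent stays within angle $\pi/8$ of that direction. Then the endpoint satisfies
$$a_+<r<p,\qquad X<0,\qquad Y<|X|/2.$$
By (5.6), it has a neighborhood disjoint from $\Omega(t)$, which is impossible for a boundary point.

So the tangent turns by at least $\pi/8$ within length $2a_+$. In the original coordinates, it turns by at least $\pi/8-O(a_+)$ within length $Ca_+$. By (5.14),
$$\log(1/a_+)\ge L-C\sqrt L\ge ce^{\kappa t/\pi}.$$
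Finally, (5.1) and (5.8) give $\|\nabla u(t)\|_\infty\ge c\sigma_*-C\ge c'e^{\kappa t/\pi}$ for large $t$. This proves Theorem 3. ∎
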